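\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\bbp{\mathbb P}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\Id{\mathrm{Id}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Asymptotic equality in the Hirzebruch--Langer inequality]
{On the asymptotic equality in the Hirzebruch--Langer inequality for complex line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL$ be an arrangement of $n$ lines in the complex projective plane with $t_k$ points of multiplicity $k$, none of them on more than $2n/3$ lines. Langer's inequality says that $\sum kt_k\geq n^2/3+n$. We prove that if $\sum kt_k=(1/3+o(1))n^2$, then $\cL$ differs from a Fermat arrangement by $o(n)$ lines. We give applications to Dirac's problem over $\C$, linear $H$-constants, Chern slopes and free arrangements.
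\end{abstract}

\maketitle

\section{Introduction}
Let $\cL$ be an arrangement of $n\ge 2$ distinct lines in $\bbp^2=\bbp^2(\C)$. We write $k_p$ for the number of lines through a point $p$, and $t_k$ $(k\geq2)$ for the number of points with $k_p=k$. The main restrictions on these numbers come from the Miyaoka--Yau inequality. Hirzebruch \cite{Hi83} deduced from it that
\begin{equation}\label{hirz}
t_2+t_3\geq n+\sum_{k\geq5}(k-4)t_k\qquad\text{if }t_n=t_{n-1}=0.
\end{equation}
Later, using its orbifold version, Langer \cite[Proposition 11.3.1]{La03} proved that
\begin{equation}\label{langer}
I(\cL):=\sum_k kt_k\geq\frac{n^2}{3}+n\qquad\text{if }k_p\leq \frac{2n}{3}\text{ for all }p.
\end{equation}

Equality holds in \eqref{langer} for the \emph{Fermat arrangements}, i.e., those projectively equivalent to
$$(x^m-y^m)(y^m-z^m)(x^m-z^m)=0,\qquad m\geq 3,$$
and for some other reflection arrangements. Hirzebruch \cite{Hi85} asked whether an arrangement with exactly $n/3+1$ intersection points on each line must come from a reflection group, and Panov \cite{Pa18} confirmed this over $\R$. Recently de Borbon and Panov \cite{dBP} gave an elementary proof of \eqref{langer} and described the equality case in terms of tight frames; see also \cite{KL}.

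These results concern exact equality. In applications, however, it is the leading constant that matters, and one meets the following problem.

\begin{problem}\label{prob}
Determine the arrangements as in \eqref{langer} with $I(\cL)=(1/3+o(1))n^2$.
\end{problem}

Our main result solves it.

\begin{theorem}\label{main}
For every $\gamma>0$ there is $\varepsilon>0$ with the following property. If no point lies on more than $2n/3$ lines of $\cL$ and $I(\cL)\leq(1/3+\varepsilon)n^2$, then $\cL$ becomes a Fermat arrangement after adding and deleting at most $\gamma n$ lines.
\end{theorem}

By \eqref{langer}, an arrangement which is not a pencil has a line with at least $n/3+1$ intersection points. This is the sharp form of Dirac's problem over $\C$ (cf. \cite{dZ}). We obtain the inverse statement.

\begin{corollary}\label{cor1}
For every $\gamma>0$ there is $\varepsilon>0$ such that the conclusion of Theorem {\rm\ref{main}} holds whenever $\cL$ is not a pencil and each of its lines contains at most $(1/3+\varepsilon)n$ intersection points.
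\end{corollary}

Three questions in the literature reduce to a special case of Problem \ref{prob}. Let $H_L$ be the infimum of $\big(n^2-\sum_{p\in Z}k_p^2\big)/|Z|$ over all arrangements and all non-empty finite sets $Z\subset\bbp^2$. It was proved in \cite{B+15} that $H_L\geq-4$, and it was asked there whether $H_L=-4$. Next, if $t_n=t_{n-1}=0$, the Chern numbers
$$\bar c_1^2=9-5n+\sum(3k-4)t_k,\qquad \bar c_2=3-2n+\sum(k-1)t_k$$
satisfy $\bar c_1^2/\bar c_2\leq8/3$ by \cite{So84}. It is conjectured in \cite{EFU} that these slopes do not accumulate above $5/2$, and in particular not at $8/3$. Finally, Pokora \cite{Po26} asked whether free arrangements of maximal multiplicity $4$ have bounded degree.

\begin{corollary}\label{cor2}
{\rm (i)} $H_L>-4$.

{\rm (ii)} $8/3$ is not an accumulation point of the slopes $\bar c_1^2/\bar c_2$.

{\rm (iii)} Free arrangements with all $k_p\leq4$ have a bounded number of lines.
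\end{corollary}

\begin{remarks}
(i). The proof is by compactness and gives no value for $\varepsilon$. We do not settle Hirzebruch's question or the full conjecture of \cite{EFU}.

(ii). We start from the frame identity used in \cite{dBP,KL}. The idea that small pieces of a dense configuration have few degrees of freedom appears in \cite{DGOS,CSY}. Here we show that suitable pieces of bounded size are exactly rigid. Only countably many angles can then occur, and this forces the lines into pencils.
\end{remarks}

Section \ref{secpre} collects the tools and an averaging formula. In Section \ref{secatoms} we show that the lines of a nearly extremal arrangement do not concentrate, and in Section \ref{secrigid} we prove the rigidity statement. Theorem \ref{main} and its corollaries are deduced in Section \ref{secproof}.

\section{Preliminaries}\label{secpre}
\subsection{Some known results}
We use the following facts.

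(a) (Kempf--Ness \cite{KN}, see also \cite{Ba98}.) Let $v_1,\dots,v_n\in\C^r\setminus0$. Assume that each subspace of dimension $j$, $0<j<r$, contains fewer than $jn/r$ of them. Then there is a Hermitian metric, unique up to a scalar, with $\sum v_iv_i^*/|v_i|^2=\frac nr\Id$. We say that the vectors are \emph{balanced} for this metric.

(b) (Szemer\'edi--Trotter over $\C$, \cite{To15,Za15}.) For $k\geq 2$, the number of points with $k_p\geq k$ is $O(n^2/k^3+n/k)$.

(c) (\cite[Proposition A.5]{GT}.) Let $A,B,C$ be subsets of an abelian group, each of size $(1+o(1))m$, such that $ab\in C$ for all but $o(m^2)$ pairs $(a,b)\in A\times B$. Then they differ by $o(m)$ elements from cosets $xH$, $yH$, $xyH$ of a finite subgroup $H$.

(d) Besicovitch's maximal inequality and differentiation theorem for Radon measures on a Euclidean space \cite[Chapter 2]{Ma95}. Moreover \cite[Theorem 2.5]{Pr87}, such a measure has a tangent measure at almost every point $p$. This is a non-zero Radon measure which is a vague limit of positive multiples of its dilations about $p$, with ratios tending to $\infty$.

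\subsection{Extremal sequences}
Until the end of Section \ref{secrigid} we fix a sequence of arrangements $\cL$ with
$$n\to\infty,\qquad k_p\leq2n/3,\qquad I(\cL)=(1/3+o(1))n^2.$$
We omit the index and pass to subsequences without comment. A statement holds for a \emph{typical} line if it holds uniformly outside a set of $o(n)$ lines.

Suppose a point has multiplicity $a$. Counting on the lines through it and using $j+1\geq2j-\binom j2$, one gets $I(\cL)\geq2a(n-a)-(n-a)^2/2$. This is at least $3n^2/8$ for $n/2\leq a\leq2n/3$. Hence we may assume
\begin{equation}\label{half}
k_p\leq n/2\quad\text{for all }p.
\end{equation}
By (a), we can choose coordinates and unit linear forms $v_L$ defining the lines so that
\begin{equation}\label{iso}
\sum_{L\in\cL}v_Lv_L^*=\frac n3\,\Id.
\end{equation}
Put $u(L,L')=|\langle v_L,v_{L'}\rangle|^2$. Then $\sqrt{1-u}$ is a distance on the dual plane, proportional to the Euclidean distance between the matrices $v_Lv_L^*$. We use the analogous distance on $\bbp^2$, of diameter $1$, and write $B(x,r)$ for closed balls. Let $\nu$ be the limit of the uniform probability measures on $\cL$ in the dual plane.

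Let $F_p=\sum_{L\ni p}v_Lv_L^*$, and let $\Pi_p$ be the orthogonal projection onto the forms vanishing at $p$. In the Hilbert--Schmidt norm,
$$\Big\|F_p-\frac{k_p}2\Pi_p\Big\|^2=k_p-\frac{k_p^2}2+\sum_{L\neq L'\ni p}u(L,L').$$
By \eqref{iso}, $\sum_{L\neq L'}u(L,L')=n^2/3-n$. Summing over the intersection points gives
$$\sum_p\Big\|F_p-\frac{k_p}2\Pi_p\Big\|^2=\frac12\Big(I(\cL)-\frac{n^2}3-n\Big)=o(n^2).$$
So the intersection points can be divided into \emph{good} and \emph{bad} ones, with $\sum_{p\text{ bad}}k_p^2=o(n^2)$ and, uniformly for good $p$ and $L\ni p$,
\begin{equation}\label{good}
F_p=\frac{k_p}2\big(\Pi_p+o(1)\big),\qquad \sum_{L'\ni p}u(L,L')=\Big(\frac12+o(1)\Big)k_p.
\end{equation}
The last sum includes $L'=L$. Thus $u=o(1)$ at a good double point, and $u=1/4+o(1)$ for each pair at a good triple point. We may declare further points bad as long as $\sum_{p\text{ bad}}k_p^2=o(n^2)$.

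Call $p$ \emph{large} if $k_p\geq n^{3/4}$. By (b) there are $O(n^{1/4})$ large points. So a typical line contains at most one of them, and $\sum_{p\text{ large}}k_p\leq n+o(n)$. Summing (b) dyadically, we get, with an absolute implied constant,
\begin{equation}\label{tail}
\sum_{K\leq k_p<n^{3/4}}k_p^2=O(n^2/K)+o(n^2).
\end{equation}

\subsection{An averaging formula}
Let $W\subset\bbp^2$ be a ball whose radius tends to $0$. We view it in a unitary affine chart $\C^2$ centred in $W$, and we allow dilations and translations of the chart. For a direction $\ell\in\bbp^1$, let $P_\ell$ be the orthogonal projection of $\C^2$ onto $\ell^\perp$, and put $u(\ell,\ell')=\tr P_\ell P_{\ell'}$.

For lines $L_i,L_j$ meeting $W$, with directions $\ell_i,\ell_j$, we write $P_i=P_{\ell_i}$, $u_{ij}=u(\ell_i,\ell_j)$ and $p_{ij}=L_i\cap L_j$. Then $u_{ij}=u(L_i,L_j)+o(1)$, and at a good point $p\in W$
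\begin{equation}\label{tight}
\sum_{L_j\ni p}P_j=\frac{k_p}2\big(\Id+o(1)\big).
\end{equation}

\begin{lemma}\label{avg}
Let $q\to\infty$, and let $\cM\subset\cL$ consist of $O(q)$ lines meeting $W$. Suppose each $L_j\in\cM$ carries a map $\delta_j:L_j\cap W\to\ell_j^\perp$ with $|\delta_j|\leq1$. Suppose that for each $p\in W$ there is $w(p)\in\C^2$ with $\delta_j(p)=P_jw(p)$ for all $L_j\in\cM$ through $p$.

Let $L_i\in\cM$. Assume that all but $o(q)$ of the lines of $\cL$ which meet $L_i$ in $W$ belong to $\cM$ and meet $L_i$ at a good point. Then, for fixed $\vartheta>0$ and any function $\varphi$ with $|\varphi|\leq1$ vanishing outside $W$,
$$\frac1q\sum_{L_j\in\cM,\ u_{ij}\leq1-\vartheta}\varphi(p_{ij})\big(u_{ij}\delta_i-P_i\delta_j\big)(p_{ij})=O(\sqrt\vartheta)+o(1).$$
\end{lemma}
\begin{proof}
Discard the points of $L_i\cap W$ which are bad, or at which more than a tenth of the lines are not in $\cM$. They carry $o(q)$ lines. At a remaining point $p$, \eqref{tight} gives $|w(p)|\leq2$. Since $P_iP_jP_i=u_{ij}P_i$,
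$$(u_{ij}\delta_i-P_i\delta_j)(p)=-P_iP_j(\Id-P_i)w(p).$$
The right-hand side makes sense for every line of $\cL$ through $p$, and its sum over these lines is $o(k_p)$ by \eqref{tight}. The lines outside $\cM$ contribute $o(q)$ in total. A line with $u_{ij}>1-\vartheta$ contributes at most $2\sqrt\vartheta$.
\end{proof}

\section{Non-concentration of the lines}\label{secatoms}
The aim of this section is to show that $\nu$ has no atoms. We first exclude isolated clusters of lines at any scale.

\begin{lemma}\label{cluster}
Fix $c,\theta>0$. There is no sequence of balls $B(x,r)$ and numbers $q,T\to\infty$ with $Tr\leq1$ such that
\begin{enumerate}
\item $O(q)$ lines meet $B(x,Tr)$, and $o(q^2)$ pairs meet at its bad points;
\item $B(x,r)$ contains at least $cq^2$ points, each lying on a pair of lines with $\theta\leq u\leq1-\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the pigeonhole principle there are radii $r\leq R<R'\leq\sqrt T\,r$, with $R'/R\to\infty$, such that only $o(q)$ lines meet $W=B(x,R')$ and miss $B(x,R)$. Take the lines meeting $B(x,R)$. Delete $o(q)$ of them, so that each remaining line meets only $o(q)$ lines at bad points of $W$. Call the resulting set $\cM$. By (2), its lines are neither all parallel nor all concurrent.

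The vector $f_j=P_jp$ does not depend on $p\in L_j$. Translate and dilate the chart so that $\sum_\cM f_j=0$ and $\max_\cM|f_j|=1$. Writing $[\,\cdot\,]$ for a point mass, let $q^{-1}\sum[\ell_j]\to\sigma$ and $q^{-1}\sum f_j[\ell_j]\to h\sigma$. By (2), $\sigma$ is not supported on two orthogonal directions. So
$$g(\ell):=\int_{\ell'\neq\ell}u(\ell,\ell')\,d\sigma(\ell')>0\quad\text{for every }\ell.$$

For fixed $\vartheta$, any two lines of $\cM$ with $u_{ij}\leq1-\vartheta$ eventually meet in $W$. Apply Lemma \ref{avg} with $\delta_j=f_j$ and $\varphi=1$ on $W$, and let $\vartheta\to0$. Every limit point $(\ell,f)$ of pairs $(\ell_i,f_i)$ then satisfies
\begin{equation}\label{foot}
g(\ell)f=\int_{\ell'\neq\ell}P_\ell h(\ell')\,d\sigma(\ell').
\end{equation}
In particular $f$ is determined by $\ell$, so $f=h(\ell)$ for $\sigma$-almost all $\ell$. As $\int h\,d\sigma=0$,
$$\int g|h|^2d\sigma=\Big|\int h\,d\sigma\Big|^2-\sum_\ell\sigma(\{\ell\})^2|h(\ell)|^2\leq0.$$
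Hence $h=0$. By \eqref{foot}, every limit point has $f=0$. This contradicts $\max|f_j|=1$.
\end{proof}

\begin{proposition}\label{noatom}
The measure $\nu$ has no atoms, and $(\nu\times\nu)\{u=0\text{ or }u=1\}=0$.
\end{proposition}
\begin{proof}
Suppose that $v$ is an atom. Let $X$ be a set of $(\nu(\{v\})+o(1))n$ lines tending uniformly to $v$.

\emph{Step 1. $\nu$ is supported on $\{v\}\cup v^\perp$.}
Suppose not, and take $\theta>0$ with $\nu\{2\theta<u(v,\cdot)<1-2\theta\}>0$. Call the lines in this range oblique. We claim that only $o(n^2)$ pairs $(L,J)$, with $L\in X$ and $J$ oblique, meet at a point which is not large.

Otherwise, by \eqref{tail}, there are $K$ and $c>0$ such that $cn^2$ good points $p$ with $k_p\leq K$ carry such a pair. At such a point $k_p\geq3$, so $\sum_{L'\ni p}(1-u(L,L'))\geq3/2-o(1)$ by \eqref{good}. Hence there is $J'\neq J$ through $p$ with $1-u(L,J')\geq1/(3K)$.

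Consider the limit of the counting measures of these triples $(p,J,J')$, divided by $n^2$. Its $(J,J')$-marginal is at most $\nu\times\nu$. On its support, $J$ and $J'$ differ from the line $v$ and meet it at $p$. By Fubini's theorem, $p$ is almost surely an atom of the image of $\nu$ under $J\mapsto J\cap v$. So the $p$-marginal has an atom. Balls shrinking slowly to this atom contradict Lemma \ref{cluster} with $q=n$. The claim follows.

A typical oblique line therefore meets all but $o(n)$ lines of $X$ at its unique large point $p$. This point is good, and it depends neither on the line nor on $\theta$. So all but $o(n)$ of the lines missing $p$ satisfy $u(v,\cdot)=o(1)$. For $L\in X$ through $p$, \eqref{iso} and \eqref{good} give
$$n/3=\sum_{L'\in\cL}u(L,L')=k_p/2+o(n),$$
which contradicts \eqref{half}.

\emph{Step 2. Three clusters.}
Call exceptional the $o(n)$ lines which are not within $o(1)$ of $\supp\nu$. We may declare bad the points at which more than a suitable fraction $o(1)$ of the lines are exceptional.

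At a good point of a line in $X$, the lines close to $v^\perp$ are close to each other. By \eqref{good} they number $(1/2+o(1))k_p$. Counting the pairs in $X$, we find that $\nu\times\nu$ charges the diagonal of $v^\perp$. So $\nu$ has a second atom, orthogonal to $v$. Apply Step 1 to both atoms and use \eqref{iso}. It follows that $\nu$ consists of three orthogonal atoms of mass $1/3$.

We take these atoms to be $y=0$, $x=0$ and the line at infinity. Let $A,B,C$ be the corresponding sets of non-exceptional lines, each of size $m+o(m)$, where $m=n/3$. Each good point is of type $AB$, $AC$ or $BC$, and lies on $(1/2+o(1))k_p$ lines from each of its two sets.

Write $a\in A$ as $y=s_a+t_ax$, and identify it with $(t_a,s_a)\in\C^2$. Two lines of $A$ meeting at an $AB$-point satisfy $|\Delta s|=o(|\Delta t|)$; we call them \emph{horizontal} partners. Two meeting at an $AC$-point satisfy $|\Delta t|=o(|\Delta s|)$; we call them \emph{vertical} partners. Exchanging $B$ and $C$ exchanges the two notions.

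Let $\beta_a$ be the number of $AB$-points on $a$. For typical $a$, these points carry $m+o(m)$ lines of $B$. So $a$ has $m-\beta_a+o(m)$ horizontal partners, and therefore
\begin{equation}\label{vert}
a\text{ has }\beta_a+o(m)\text{ vertical partners.}
\end{equation}

\emph{Step 3. The scale of $A$.}
Fix a small absolute constant $\eta_0<1/25$. Take a smallest ball in $\C^2$ containing $(1-\eta_0)|A|$ points of $A$. Let $r$ be its radius, and rescale it to the unit ball. The uniform measure on $A$ tends vaguely to a measure of mass $1-\eta$, with $\eta\leq\eta_0$. We claim that $\eta=0$.

Otherwise, up to $o(m)$ points, $A$ consists of a bulk of $(1-\eta)m$ points within distance $R$ of the origin and $\eta m$ points beyond distance $R^2$, for some $R\to\infty$. A far point sees the whole bulk in one direction, up to $o(1)$. So its partners in the bulk are all of one kind. By symmetry, there is a set $O$ of at least $\eta m/3$ typical far points whose partners in the bulk are horizontal. By \eqref{vert}, $\beta_a\leq2\eta m$ for $a\in O$.

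For an $AB$-point $p$ which is not large, let $x_p$ and $y_p$ count the lines of $O$ and of the bulk through $p$. By \eqref{half}, a good large point carries at most $(3/4+o(1))m$ lines of $A$. Hence
$$\sum x_py_p\geq\frac{m|O|}5,\qquad\sum x_p\leq2\eta m|O|,\qquad\sum x_p^2\leq|O|^2+\sum x_p\leq7|O|^2.$$
The points with $y_p\leq1/(20\eta)$ contribute at most $m|O|/10$ to the first sum. By Cauchy--Schwarz, $\sum y_p^2\geq m^2/700$ over the other points. This contradicts \eqref{tail} if $\eta_0$ is small enough.

So the limit is a probability measure. It is not a point mass, by the minimality of $r$. Any two points of its support share a coordinate, so the support lies on a horizontal or a vertical line. By symmetry, we may assume that the limit law $\tau$ of the rescaled slope $t$ is not a point mass.

\emph{Step 4. The contradiction.}
Let $\psi$ be a bounded continuous real function with $\int\psi\,d\tau=0$, and let $\psi_a$ be its value at the rescaled slope of $a$. All but $o(m^2)$ vertical pairs satisfy $\psi_a-\psi_{a'}=o(1)$. Expand $(\sum_a\psi_a)^2=o(m^2)$. The horizontal pairs contribute $\sum_p(\sum_{a\ni p}\psi_a)^2-\sum_a\beta_a\psi_a^2$, where $p$ runs over the $AB$-points. By \eqref{vert}, the vertical pairs contribute $\sum_a\beta_a\psi_a^2+o(m^2)$. Thus
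$$\sum_p\Big(\sum_{a\ni p}\psi_a\Big)^2=o(m^2).$$
By Cauchy--Schwarz, a typical $b\in B$ satisfies
\begin{equation}\label{indep}
\sum_{p\in b}\Big|\sum_{a\ni p}\psi_a\Big|=o(m).
\end{equation}
By a diagonal argument, we may require this simultaneously for the functions $\psi=\chi-\int\chi\,d\tau$, with $\chi$ in a countable dense subset of $C_c(\C)$.

Fix a typical $a_0\in A$ with bounded rescaled slope. Choose typical lines $b,b'\in B$ whose intersections with $a_0$ are as far apart as possible. These intersections are distinct, by \eqref{half}. After a shear and a translation, they are $(0,0)$ and $(D,0)$. Use the coordinates $x/D$ and $y/(rD)$. Then $b$ and $b'$ tend to the lines $x=0$ and $x=1$. The lines of $A$ take the form $y=s+tx$, where the law of $t$ tends to a translate of $\tau$.

All typical lines of $B$ meet $a_0$ in the disc $|x|\leq1$. Hence all but $o(m)$ horizontal partners of $a_0$ do so too, and they satisfy $|s|\leq|t|$. These partners make up a positive proportion of $A$, since $\tau$ is not a point mass. So the vague limit of the law of $(t,s)$ is a non-zero finite measure. Disintegrate it over the limit law of $t$ into finite measures $\lambda_t$ in the variable $s$.

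By \eqref{indep} for $b$, the measure $\lambda_t$ is independent of $t$ almost everywhere. By \eqref{indep} for $b'$, so is its translate by $t$. Thus a non-zero finite measure on $\C$ is invariant under a non-zero translation, which is absurd.

Hence $\nu$ has no atoms, and $\{u=1\}$ is null. Two distinct sets $v^\perp$ meet in a single point, so only countably many of them have positive measure. Therefore $\{u=0\}$ is null as well.
\end{proof}

From now on all double points are declared bad. This is allowed by Proposition \ref{noatom}.

\section{Rigidity of small pieces}\label{secrigid}
Let $\pi\leq\nu\times\nu$ be the limit of $n^{-2}\sum[(L,L')]$, the sum being over the ordered pairs of distinct lines meeting at a point which is not large. This section proves the following.

\begin{proposition}\label{atomic}
The law of $u$ under $\pi$ is purely atomic.
\end{proposition}

Call an arrangement \emph{rigid} if every first-order deformation preserving its concurrences comes from $\mathfrak{pgl}_3$. The orbit of a rigid arrangement is open in its realization scheme. So there are only finitely many rigid arrangements of at most $M$ lines, up to projective equivalence. Let $\Phi_M$ be the finite set of projective classes of tuples of concurrent lines which occur in them.

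Suppose that the proposition fails. Call a good point \emph{regular} if $4\leq k_p\leq K$ and $\theta\leq u\leq1-\theta$ for all pairs of its lines. Triple points contribute only to the atom $u=1/4$. So by \eqref{tail} and Proposition \ref{noatom}, we can fix $K$ and $\theta$ such that the limit law of $u$ on the pairs at regular points is not purely atomic.

By the uniqueness in (a), the regular points with class in $\Phi_M$ contribute to this law only at finitely many values. Let $S$ be the set of the other regular points. Then $|S|\geq cn^2$ for $n$ large in terms of $M$, with $c>0$ \emph{independent of $M$}.

We now let $M\to\infty$, taking $n=n(M)$ sufficiently large. We shall find a rigid subarrangement of at most $M$ lines containing all the lines through some point of $S$. This will be a contradiction. Implied constants do not depend on $M$.

\subsection{Choice of a small ball}
Let $\omega(Z)$ be the number of pairs of lines meeting in $Z$, and put $N(x,r)=|S\cap B(x,r)|$. There is $C_0=C_0(\theta)\geq 1$ such that, for $R\geq r$,
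\begin{equation}\label{count}
\#\{L:L\cap B(x,R)\neq\emptyset\}\cdot\sqrt{N(x,r)}\leq2\,\omega\big(B(x,C_0R)\big).
\end{equation}
Indeed, fix such a line $L$. Each regular point lies on two lines at distance at least $\sqrt\theta/2$ from $L$. So at least $\sqrt{N(x,r)}$ such lines meet $B(x,r)$, and each of them meets $L$ in $B(x,C_0R)$.

Choose $\theta_j>0$ with $(\nu\times\nu)\{u\geq1-\theta_j\}\leq4^{-j}$. Let $\omega_j$ and $\omega_{\rm bad}$ be the parts of $\omega$ given by the pairs with $u\geq1-\theta_j$ and by the bad points, respectively. Put $C=2C_0$ and
$$\omega'=\omega+M^2\omega_{\rm bad}+\sum_{j=1}^M2^j\omega_j.$$
For large $n$, the total mass of $\omega'$ is at most $2n^2$.

\begin{lemma}\label{window}
For large $M$ there are $x$ and $r\leq1/M$ such that $N(x,r)\geq M$ and $\omega'(B(x,Cr))=O(M)$.
\end{lemma}
\begin{proof}
For $x\in S$, let $r_x$ be the least radius with $N(x,r_x)\geq M$. Covering $\bbp^2$ by $O(M^4)$ sets of diameter at most $1/M$, we see that only $O(M^5)$ points have $r_x>1/M$. By the maximal inequality, there are a constant $A$ and a set $S'\subset S$ with $|S'|\geq|S|/2$ such that, for $x\in S'$,
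$$r_x\leq1/M,\qquad\omega'(B(x,r))\leq A\,N(x,r)\ \text{ for all }r.$$
There is a constant $T$ such that, for large $M$,
\begin{equation}\label{growth}
N(x,Tr)\geq2N(x,r)\qquad\text{whenever }x\in S',\ r_x\leq r\leq1/T.
\end{equation}
Otherwise we get a sequence of counterexamples with $T,M\to\infty$. By \eqref{count}, it contradicts Lemma \ref{cluster}, with $q=\sqrt{N(x,r)}$ and with $T/C_0$ in place of $T$.

It suffices to show that if $N(x,Cr_x)>DM$ for all $x\in S'$, then $D=O(1)$. For $x\in S'$, let $j\geq0$ be minimal such that $R_x=3^jCr_x$ satisfies $N(x,3R_x)\leq3^5N(x,R_x)$. Then $R_x\leq3$ and
$$N_x:=N(x,R_x)\geq3^{5j}DM.$$
Let $x$ send mass $1/N_x$ to every point of $S\cap B(x,R_x)$. The total mass sent is $|S'|$.

Fix $y\in S$. Sort the points sending mass to $y$ by $j$ and by $l=\lfloor\log_3R_x\rfloor$. The ball $B(y,3^{l+1})$ is covered by $O(3^{4j})$ sets of diameter less than $3^{l-j}/C$. By the definition of $r_x$, there are thus $O(3^{4j}M)$ senders with given $(j,l)$.

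Let $x_0$ be a sender with minimal $R_{x_0}$, and let $l_0$ be its value of $l$. For every sender $x$ we have $B(x_0,R_x)\subset B(x,3R_x)$. By \eqref{growth}, $N_x\geq c'2^{\alpha(l-l_0)}DM$ for some constants $c',\alpha>0$. A weighted geometric mean of the two lower bounds gives
$$1/N_x=O\big(3^{-9j/2}\,2^{-\alpha(l-l_0)/10}/(DM)\big).$$
Summing over $j\geq0$ and $l\geq l_0$, we find that $y$ receives mass $O(1/D)$. So $|S'|=O(|S|/D)$, and $D=O(1)$.
\end{proof}

For large $M$, the ball $B(x,Cr)$ of Lemma \ref{window} contains no bad point. By \eqref{count}, only $O(\sqrt M)\leq M$ lines meet $B(x,2r)$.

\subsection{The limit distribution of the lines}
Dilate the chart at $x$ by $1/r$, and let $U$ be the open ball of radius $3/2$. Form the measure $M^{-1}\sum[(p_{ij},\ell_i,\ell_j)]$ over the ordered pairs meeting in $U$. It tends to a finite measure $\int[p]\otimes\kappa_p\,d\mu_0(p)$, where the $\kappa_p$ are probability measures on $\bbp^1\times\bbp^1$. Because of the terms $2^j\omega_j$ in $\omega'$, almost every $\kappa_p$ vanishes on the diagonal. The counting measure of $S\cap U$, divided by $M$, tends to a non-zero measure $a(p)\mu_0$.

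Choose a Lebesgue point of both $p\mapsto\kappa_p$ and $a$, at which $a>0$, the measure $\kappa_p$ vanishes on the diagonal, and $\mu_0$ has a tangent measure $\mu$. Dilate about this point and take a diagonal sequence. We get new charts and numbers $q\to\infty$ such that, vaguely on all of $\C^2$,
\begin{equation}\label{limit}
q^{-2}\sum_{i\neq j}[(p_{ij},\ell_i,\ell_j)]\to\mu\otimes\kappa,\qquad q^{-2}\sum_{p\in S}[p]\to a\mu.
\end{equation}
Here $a>0$ is a constant and $\kappa$ vanishes on the diagonal. We translate so that $0\in\supp\mu$.

Each fixed ball of $\C^2$ eventually contains no bad point and meets at most $M$ lines. By \eqref{count}, it meets $O(q)$ lines. So $q^{-1}\sum[L_j]$ tends to a Radon measure $\rho$ on the space of affine lines. Write $\rho=\int\rho_\ell\,d\sigma(\ell)$, with $\sigma$ finite and $\rho_\ell$ a non-zero Radon measure on $\C^2/\ell$.

Among the lines meeting a fixed ball, all but $o(q)$ are within $o(1)$ of $\supp\rho$. We call the others \emph{stray}. They contain only $o(q^2)$ intersection points in that ball. Hence
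\begin{equation}\label{spoint}
\text{some point of $S$ in the unit ball lies on no stray line.}
\end{equation}
In particular, $\supp\sigma$ contains a balanced tuple of at least four distinct directions.

\begin{lemma}\label{haar}
There is a real subspace $V\subset\C^2$ of dimension $2d$, $d\in\{1,2\}$, such that almost every $\rho_\ell$ is a Haar measure on the $d$-dimensional image of $V$ in $\C^2/\ell$. Moreover:

{\rm (i)} if $d=1$, then $V=\R^2$ in suitable unitary coordinates, and all directions in $\supp\sigma$ are real;

{\rm (ii)} if $d=2$, then the $P_\ell$ with $\ell\in\supp\sigma$ span the Hermitian $2\times2$ matrices.
\end{lemma}
\begin{proof}
On non-parallel pairs, the first limit in \eqref{limit} is also $\rho\times\rho$. So for almost all $\ell\neq\ell'$, the measure $\mu$ is proportional to $\rho_\ell\times\rho_{\ell'}$ on $\C^2=\C^2/\ell\times\C^2/\ell'$.

Choose four distinct $\sigma$-generic directions. In suitable linear coordinates, the four projections are $x$, $y$, $x+y$ and $x+\lambda y$. Let $\rho_1,\dots,\rho_4$ be the corresponding measures. Comparing $\rho_1\times\rho_2$ with $\rho_1\times\rho_3$, we see that the translate of $\rho_3$ by $-x$ is a fixed multiple of $\rho_2$ for all $x\in\supp\rho_1$. As $0\in\supp\rho_1$, the measure $\rho_2$ is invariant under translation by $\supp\rho_1$. The same holds with $1$ and $2$ exchanged. So $\rho_1$ and $\rho_2$ are Haar measures on one closed subgroup $\Lambda\subset\C$.

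The group $V=\Lambda^2=\supp\mu$ is the product of any two of its four projections. This gives $\lambda\Lambda=(1-\lambda)\Lambda=\Lambda$. If $\Lambda$ were discrete, $\mu$ would have an atom, contrary to \eqref{limit} and Lemma \ref{cluster}. If $\Lambda\cong\R\times\Z$, then both $\lambda$ and $1-\lambda$ would be $\pm1$, which is impossible. So $\Lambda$ is a real line or $\C$, and the first assertion follows.

We rescale $\sigma$ so that $\rho_\ell$ is the Lebesgue measure on $P_\ell V$. Then the lines of direction $\ell'$ cross a line $L\in\supp\rho$ of direction $\ell$ along $L\cap V$, with density
\begin{equation}\label{density}
\big(1-u(\ell,\ell')\big)^{d/2}.
\end{equation}

(i). The conjugation fixing $V$ fixes each direction of our balanced tuple. By the uniqueness in (a), it preserves the norm of $\C^2$. So the Hermitian form is real on $V$.

(ii). Identify $\ell$ with a unit vector $\xi\in\R^3$, so that $P_\ell-\frac12\Id$ is linear in $\xi$ and $u=(1+\xi\cdot\xi')/2$. At a good point $\sum\xi_i=o(k_p)$, so
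$$\sum_{i\neq j}\xi_i=o(k_p^2),\qquad\sum_{i\neq j}(1+2\,\xi_i\cdot\xi_j)=k_p(k_p-3)+o(k_p^2).$$
There are no double points, and $k_p\geq4$ on $S$. By \eqref{limit}, $\int\xi\,d\kappa=0$ and $\int(1+2\,\xi\cdot\xi')\,d\kappa>0$.

By \eqref{density}, $\kappa$ is proportional to $(1-\xi\cdot\xi')\,\sigma\times\sigma$. Let $e$ and $\Sigma$ be the $\sigma$-averages of $\xi$ and $\xi\xi^t$. The two relations read $\Sigma e=e$ and $1+|e|^2-2\tr\Sigma^2>0$. Since $\sigma$ is not supported on two antipodal points, $1$ is not an eigenvalue of $\Sigma$, and so $e=0$. Then $\tr\Sigma=1$ and $\tr\Sigma^2<1/2$ force $\Sigma$ to have rank $3$. Thus $\supp\sigma$ lies in no affine plane, which is the assertion.
\end{proof}

\subsection{Proof of Proposition \ref{atomic}}
Let $\cM$ be the set of non-stray lines at distance at most $2$ from the origin. It has at most $M$ elements. By \eqref{spoint}, the following lemma contradicts the definition of $S$, and so completes the proof.

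\begin{lemma}
The arrangement $\cM$ is eventually rigid.
\end{lemma}
\begin{proof}
A first-order deformation of $L_j$ is a complex affine map $\delta_j:L_j\to\ell_j^\perp$. Concurrence at $p$ is preserved exactly when $\delta_j(p)=P_jw(p)$ for some vector $w(p)$ and all $L_j\in\cM$ through $p$. Let $\|\delta\|$ be the maximum of the $|\delta_j|$ on the ball of radius $3$. If $\cM$ is not rigid, we can choose such a deformation with $\|\delta\|=1$ and at distance $1$ from the deformations induced by $\mathfrak{pgl}_3$.

Let $W$ be the open ball of radius $2$, and put
$$g(\ell)=\int u(1-u)^{d/2}\,d\sigma(\ell'),\qquad u=u(\ell,\ell').$$
This function is continuous and positive on $\bbp^1$. By Lemma \ref{haar}, the point of a line $L\in\supp\rho$ nearest to the origin lies in $V$.

\emph{Step 1. Passing to the limit.}
The limit points $(L,\delta_L)$ of the pairs $(L_j,\delta_j)$ form a compact set. Let $\tilde\rho$ be the limit of $q^{-1}\sum_\cM[(L_j,\delta_j)]$. Consider a limit point with $L\cap W\neq\emptyset$, of direction $\ell$. For $\varphi\in C_c(W)$, Lemma \ref{avg} with $\vartheta\to0$ and \eqref{density} give
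$$g(\ell)\int_{L\cap V}\varphi\,\delta_L=\int_{\ell'\neq\ell}\big(\varphi\,P_\ell\delta_{L'}\big)(L\cap L')\,d\tilde\rho.$$
So $\delta_L$ is determined by $L$. By compactness, it depends continuously on $L$. For $p\in V\cap W$, the continuous function $\eta(\ell)=\delta_{p+\ell}(p)$ on $\supp\sigma$ therefore satisfies
\begin{equation}\label{eta}
g(\ell)\eta(\ell)=\int(1-u)^{d/2}P_\ell\,\eta(\ell')\,d\sigma(\ell').
\end{equation}

\emph{Step 2. The limit is a projective vector field.}
Translations are deformations, so $\ell\mapsto P_\ell b$ also satisfies \eqref{eta} for every $b\in\C^2$. Define $w_\infty(p)\in\C^2$ by requiring that $\eta'(\ell)=\eta(\ell)-P_\ell w_\infty(p)$ have integral zero.

The kernel $u=\tr P_\ell P_{\ell'}$ is positive semi-definite. So is $1-(1-u)^{d/2}$, being a power series in $u$ with non-negative coefficients. By \eqref{eta},
$$\int g|\eta'|^2d\sigma=\iint(1-u)^{d/2}\langle\eta'(\ell'),\eta'(\ell)\rangle\,d\sigma\,d\sigma\leq\Big|\int\eta'\,d\sigma\Big|^2=0.$$
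Hence $\delta_L=P_\ell w_\infty$ on $L\cap V\cap W$. Thus $w_\infty$ is continuous on $V\cap W$, and $t\wedge w_\infty$ is affine along the lines of direction $t$, for every $[t]\in\supp\sigma$. Derivatives below are taken as distributions.

Suppose $d=2$. The sesquilinear form $(t,t')\mapsto t\wedge\bar\partial_{t'}w_\infty$ vanishes at $(t,t)$ for these directions. By Lemma \ref{haar}(ii) it is zero, so $w_\infty$ is holomorphic.

For both values of $d$, the cubic form $t\wedge\partial_t^2w_\infty$ vanishes in four directions, hence identically. Writing $w_\infty=(w_1,w_2)$, this means
$$\partial_1^2w_2=\partial_2^2w_1=0,\qquad\partial_1^2w_1=2\partial_1\partial_2w_2,\qquad\partial_2^2w_2=2\partial_1\partial_2w_1.$$
The solutions are $w_\infty(z)=b+Gz+l(z)z$, with $G$ a matrix and $l$ a linear form. These are the vector fields of $\mathfrak{pgl}_3$.

Subtract from $\delta$ the deformation induced by $w_\infty$. The new $\delta$ satisfies $\|\delta\|\geq1$, and it tends to zero uniformly on the lines at distance at most $1$ from the origin.

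\emph{Step 3. Propagation to all of $\cM$.}
Fix $\vartheta<1/10$ with $(\sqrt\vartheta+6\vartheta)\,\sigma(\bbp^1)<\min g$, and put $\zeta=\vartheta/4$. Suppose that $\delta$ tends to zero on the lines at distance at most $R$, where $R\geq1$. We show that it does so on any convergent sequence $L_i\in\cM$ at distance between $R$ and $R+\zeta$.

Let $f$ be the point of $L_i$ nearest to the origin. Let $\Delta\subset L_i$ be a disc of fixed radius, lying within distance $\zeta$ of $f$, whose centre tends to a point of $V$. Call a line $L_j$ through $p\in\Delta$ \emph{steep} if $u_{ij}\leq1-\vartheta$. Its distance from the origin is
$$|P_jp|\leq\sqrt{1-\vartheta}\,|f|+\zeta\leq|f|-\zeta\leq R.$$
So a steep line belongs to $\cM$ unless it is stray.

For an intersection point $p\in\Delta$, let $Q_p$ be the sum of the $P_j$ over the steep lines of $\cM$ through $p$. Let $k'_p$ and $e_p$ be the numbers of non-steep and of stray lines through $p$. By \eqref{tight}, $\sum_{L_j\ni p}u_{ij}=(1/2+o(1))k_p$. Hence at least a third of the lines through $p$ are steep, and the least eigenvalue of $Q_p$ satisfies
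$$\lambda_{\min}(Q_p)\geq\frac{k_p}2-k_p'-e_p-o(k_p)\geq\sum_{L_j\ni p\text{ steep}}u_{ij}-\vartheta k_p-e_p-o(k_p).$$
Summing over $\Delta$,
$$\sum_{p\in\Delta}\big(\lambda_{\min}(Q_p)-\vartheta k_p\big)\geq\sum_{L_j\text{ steep},\ p_{ij}\in\Delta}(u_{ij}-6\vartheta)-o(q).$$
By \eqref{density} and the choice of $\vartheta$, the right-hand side is eventually positive. So some $p\in\Delta$ has $\lambda_{\min}(Q_p)\geq\vartheta k_p$. At this point
$$\vartheta k_p|w(p)|^2\leq\langle Q_pw(p),w(p)\rangle=o(k_p),$$
and so $\delta_i(p)\to0$. Apply this to two discs a fixed distance apart. It follows that the affine map $\delta_i$ tends to zero.

After finitely many such steps we get $\|\delta\|\to0$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{secproof}
\subsection{Proof of Theorem \ref{main}}
Suppose that the theorem fails for some $\gamma$. Take counterexamples with $\varepsilon\to0$. By \eqref{langer} we have $n\to\infty$, so the previous sections apply.

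Order the points by decreasing multiplicity. Let $\nu_s$ be the limit of the counting measure of the lines through the $s$-th point, divided by $n$. Keep only the indices $s$ for which its mass $\alpha_s$ is positive. Two pencils share at most one line, so $\nu_0=\nu-\sum\nu_s\geq0$. Since $\sum_{p\text{ large}}k_p\leq n+o(n)$, we have
$$\pi=\nu\times\nu-\sum_{s\geq1}\nu_s\times\nu_s.$$
By Proposition \ref{atomic}, $u$ has a purely atomic law under $\nu_0\times\nu_0$, and under $\nu_s\times\nu_t$ for $s\neq t$.

For a non-zero measure $\nu'\leq\nu$, choose an irreducible real algebraic subset $Y$ of the dual plane, of minimal dimension with $\nu'(Y)>0$. It is infinite by Proposition \ref{noatom}, and its proper algebraic subsets are null. So for each $w$, the function $u(\cdot,w)$ either is constant on $Y$ or has a law without atoms under $\nu'|_Y$.

Suppose $\nu_0\neq0$, and take $\nu'=\nu_0$. For $w\in Y$ the function $u(\cdot,w)$ is not constant on $Y$, since it equals $1$ only at $w$. So the law of $u$ on $Y\times Y$ has no atoms, a contradiction. Hence $\nu_0=0$.

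The measure $\nu_s$ lives on $\bbp(E_s)$, where $E_s=e_s^\perp$ is a plane of linear forms and $|e_s|=1$. Let $\Pi_s$ be the projection onto $E_s$. By \eqref{good}, $\int vv^*d\nu_s=\frac{\alpha_s}2\Pi_s$. Since $\sum\alpha_s=1$, \eqref{iso} gives
\begin{equation}\label{centres}
\sum_s\alpha_s\,e_se_s^*=\frac13\Id.
\end{equation}

Let $s\neq t$, and take $\nu'=\nu_s$, so that $Y\subset\bbp(E_s)$. For $\nu_t$-almost every $w$, the function $|\langle\cdot,\Pi_sw\rangle|^2$ is constant on $Y$. If $\Pi_sw\neq0$, then $Y$ lies on a circle of the sphere $\bbp(E_s)$ having $[\Pi_sw]$ as a pole. This circle is unique, since $Y$ is infinite. If $e_s$ and $e_t$ were not orthogonal, $\Pi_s$ would be injective on $E_t$, and $\nu_t$ would be supported on two points. This is excluded by Proposition \ref{noatom}.

So the $e_s$ are pairwise orthogonal. By \eqref{centres} there are exactly three of them, and each $\alpha_s=1/3$. Thus all but $o(n)$ lines pass through three non-collinear points. In suitable coordinates these lines are
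$$x=ay\ \ (a\in A),\qquad y=bz\ \ (b\in B),\qquad x=cz\ \ (c\in C),$$
where $A,B,C\subset\C^*$ have size $(1/3+o(1))n$.

In this subarrangement there are $(1/3+o(1))n^2$ pairs of lines from different pencils. Away from the three centres, a triple point uses three such pairs and contributes $3$ to $I$. A double point uses one pair and contributes $2$. So there are only $o(n^2)$ double points, i.e., $ab\in C$ for all but $o(n^2)$ pairs $(a,b)$.

By (c), after scaling the coordinates, $A$, $B$ and $C$ differ by $o(n)$ elements from one finite group of roots of unity. Hence $\cL$ differs from a Fermat arrangement by $o(n)$ lines. This contradicts the choice of the sequence. \qed

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Corollary {\rm\ref{cor1}}]
A line of $\cL$ missing $p$ contains at least $k_p$ intersection points. So $k_p\leq2n/3$ for all $p$, if $\varepsilon\leq1/3$. Also $I(\cL)\leq(1/3+\varepsilon)n^2$, and Theorem \ref{main} applies.
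\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor2}}]
Put $s=\sum t_k$ and $E=\sum(4-k)t_k$. We claim that $E\geq cs$ for an absolute constant $c\in(0,1]$, unless $\cL$ is a pencil. This is clear if $t_{n-1}\neq0$.

Suppose some point has multiplicity $a>2n/3$, with $l=n-a\geq2$. Then $t_2\geq al-l(l-1)\geq al/2$ and $s\leq2al$. By \eqref{hirz},
\begin{equation}\label{bigp}
E\geq n+t_2\geq n+s/4.
\end{equation}

Otherwise \eqref{langer} holds, and it can be written as
$$3I(\cL)-n(n-1)=4t_2+3t_3-\sum_{k\geq5}k(k-4)t_k\geq4n.$$
It follows that $E\geq\frac65t_2+\frac25t_3$. If $E<cs$, then $t_2+t_3=O(cn^2)$, and so $I(\cL)\leq(1/3+O(c))n^2$. For small $c$, Theorem \ref{main} gives $t_3\geq n^2/10$, a contradiction. The claim is proved.

(i). For every $\cL$, pencils included, and every $Z$,
$$n^2-\sum_{p\in Z}k_p^2+(4-c)|Z|\geq n^2-\sum(k^2-4+c)t_k=n+E-cs\geq0.$$
Hence $H_L\geq-4+c$.

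(ii). We have $8\bar c_2-3\bar c_1^2=E-n-3$ and $\bar c_2\leq3s$. If all $k_p\leq2n/3$, then $4s\geq I(\cL)\geq n^2/3$. Otherwise \eqref{bigp} holds and $s>2n/3$. In both cases $E-n-3\geq c's$ for large $n$, with an absolute $c'>0$. So $\bar c_1^2/\bar c_2\leq8/3-c'/9$ for large $n$. The remaining values of $n$ give finitely many slopes.

(iii). Such an arrangement has $t_2+t_3\leq3(n-1)/2$ by \cite[Proposition 3.1]{JL}. So $E\leq3n$, while $s\geq n(n-1)/12$. The claim bounds $n$.
\end{proof}

\begin{thebibliography}{DGOS}

\bibitem[Ba98]{Ba98} Barthe, F.
{\it On a reverse form of the Brascamp--Lieb inequality}.
Invent. Math. 134 (1998), 335--361.

\bibitem[B+15]{B+15} Bauer, Th.; Di Rocco, S.; Harbourne, B.; Huizenga, J.; Lundman, A.; Pokora, P.; Szemberg, T.
{\it Bounded negativity and arrangements of lines}.
Int. Math. Res. Not. (2015), 9456--9471.

\bibitem[CSY]{CSY} Currier, G.; Solymosi, J.; Yu, H.-H. H.
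{\it On the structure of extremal point-line arrangements}, arXiv:2409.06115.

\bibitem[dBP]{dBP} de Borbon, M.; Panov, D.
{\it The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv:2601.15430.

\bibitem[dZ18]{dZ} de Zeeuw, F.
{\it Spanned lines and Langer's inequality}, arXiv:1802.08015.

\bibitem[DGOS]{DGOS} Dvir, Z.; Garg, A.; Oliveira, R.; Solymosi, J.
{\it Rank bounds for design matrices with block entries and geometric applications}.
Discrete Anal. (2018), no. 5.

\bibitem[EFU]{EFU} Eterovi\'c, S.; Figueroa, F.; Urz\'ua, G.
{\it On the geography of line arrangements}, arXiv:1805.00990.

\bibitem[GT13]{GT} Green, B.; Tao, T.
{\it On sets defining few ordinary lines}.
Discrete Comput. Geom. 50 (2013), 409--468.

\bibitem[Hi83]{Hi83} Hirzebruch, F.
{\it Arrangements of lines and algebraic surfaces}.
In: Arithmetic and Geometry, Vol. II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

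\bibitem[Hi85]{Hi85} ------,
{\it Algebraic surfaces with extreme Chern numbers}.
Russian Math. Surveys 40 (1985), no. 4, 135--145.

\bibitem[JL25]{JL} Janasz, M.; Le\'sniak, I.
{\it On free line arrangements with double, triple and quadruple points}, arXiv:2504.05872.

\bibitem[KN79]{KN} Kempf, G.; Ness, L.
{\it The length of vectors in representation spaces}.
In: Algebraic Geometry, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem[KL26]{KL} Kroeker, M. E.; Lund, B.
{\it Ordinary lines, point degrees, and matroid density}, arXiv:2610.21415.

\bibitem[La03]{La03} Langer, A.
{\it Logarithmic orbifold Euler numbers of surfaces with applications}.
Proc. London Math. Soc. 86 (2003), 358--396.

\bibitem[Ma95]{Ma95} Mattila, P.
{\it Geometry of sets and measures in Euclidean spaces}.
Cambridge University Press, 1995.

\bibitem[Pa18]{Pa18} Panov, D.
{\it Real line arrangements with the Hirzebruch property}.
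Geom. Topol. 22 (2018), 2697--2711.

\bibitem[Po26]{Po26} Pokora, P.
{\it On combinatorial bounds for the total Tjurina numbers of certain curves and surfaces with isolated singularities}, arXiv:2602.21982.

\bibitem[Pr87]{Pr87} Preiss, D.
{\it Geometry of measures in $\R^n$: distribution, rectifiability, and densities}.
Ann. of Math. 125 (1987), 537--643.

\bibitem[So84]{So84} Sommese, A. J.
{\it On the density of ratios of Chern numbers of algebraic surfaces}.
Math. Ann. 268 (1984), 207--221.

\bibitem[To15]{To15} T\'oth, C. D.
{\it The Szemer\'edi--Trotter theorem in the complex plane}.
Combinatorica 35 (2015), 95--126.

\bibitem[Za15]{Za15} Zahl, J.
{\it A Szemer\'edi--Trotter type theorem in $\R^4$}.
Discrete Comput. Geom. 54 (2015), 513--572.

\end{thebibliography}
\end{document}
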